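\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conj}[1]{\overline{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

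\begin{document}

\title[Sum-product patterns over finite fields]{Szemer\'edi's theorem and asymptotic independence for sum-product patterns over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study patterns $P_i(x,y) = y^{e_i}x + b_i(y)$, $0 \leq i \leq k$, in dense subsets of $\FF_p$, where the exponents $e_i \geq 0$, the polynomials $b_i$ and the length are arbitrary.
If every $b_i$ vanishes at $1$, we show that every dense set contains a positive proportion of all copies of the pattern.
This is a common extension of the polynomial Szemer\'edi theorem in $\FF_p$ and of Szemer\'edi's theorem for geometric progressions.
We also show that the constraints `$P_i(x,y) \in A_i$' are asymptotically independent for all sets $A_i$ if and only if the $P_i$ satisfy no additive and no multiplicative identity.
Both results come from an inverse theorem: the only obstructions to uniformity are products of additive nilsequences and shifted multiplicative nilsequences.
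\end{abstract}

\maketitle

\section{Introduction}

For about a quarter of the residues $z$ modulo a large prime $p$, both $z$ and $z+1$ are squares.
More generally, Weil's bound shows that the conditions `\emph{$z+j$ is a square}' for $0 \leq j \leq k$ are asymptotically independent of each other and of the condition `\emph{$z$ lies in a given interval}'.
With two variables, independence may even hold for arbitrary sets.
The conditions `$x \in A$', `$x+y \in B$' and `$xy \in C$' are asymptotically independent for all $A,B,C \subseteq \FF_p$, a phenomenon going back to Shkredov~\cite{Shk}.

Recently, Soe and Souza~\cite{SS} showed that constraints such as `\emph{$A$ is sum-free}' and `\emph{$A$ is product-free}' are asymptotically independent.
Each of their constraints is a single equation in a single group, so it is governed by characters, and Weil's bound separates the different groups.
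In this work we consider configurations of any length in which addition and multiplication occur together.
Characters no longer suffice, and it is not clear in advance which groups are relevant.

\subsection{Sets without sum-product patterns}

Let $y = (y_1,\dotsc,y_m)$ and write $y^e$ for the monomial with exponent $e \in \ZZ_{\geq 0}^m$.
A \emph{sum-product pattern} is a list of polynomials
\begin{equation}\label{eq:pattern}
 P_i(x,y) = y^{e_i}x + b_i(y), \qquad b_i \in \ZZ[y], \qquad 0 \leq i \leq k,
\end{equation}
no two of which differ by a constant.
Little is lost by thinking of $m = 1$.

If all $e_i$ are zero, then \eqref{eq:pattern} is a polynomial progression, the subject of the theorem of Bergelson and Leibman~\cite{BL96}.
If all $b_i$ are zero, then it is part of a geometric progression, and Szemer\'edi's theorem in $\FF_p^\times$ applies.
In both cases the maps $x \mapsto P_i(x,y)$ commute.
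In general they generate a solvable group of exponential growth.
This is a real obstacle: multiple recurrence extends to nilpotent groups, by work of Leibman~\cite{Lei}, but Bergelson and Leibman~\cite{BL04} showed that even the analogue of Roth's theorem fails for solvable groups of exponential growth.

The density results that we know for mixed patterns concern short ones.\footnote{There is also a large literature on colourings. For instance, Moreira~\cite{Mor} found monochromatic copies of $\{x,x+y,xy\}$, and of many longer patterns, in the integers.}
Besides Shkredov's theorem, Bergelson and Moreira~\cite{BM} treated $\{x+y,xy\}$ in countable and finite fields, Kousek~\cite{Kou} treated $\{x+Q(y),xy\}$, and Richter and Tsinas~\cite{RT} treated $\{x,x+y,xy\}$ in the integers.
Our first result covers every sum-product pattern that collapses to a point at $y = \one = (1,\dotsc,1)$.

\begin{theorem}\label{thm:szemeredi}
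Let $P_0,\dotsc,P_k$ be a sum-product pattern with $P_i(x,\one) = x$ for all $i$.
For every $\alpha > 0$ there is $c > 0$ such that, for every prime $p$ and every $A \subseteq \FF_p$ with $|A| \geq \alpha p$,
\[
 \big|\big\{(x,y) \in \FF_p^{1+m} : P_0(x,y),\dotsc,P_k(x,y) \in A\big\}\big| \geq c\,p^{1+m}.
\]
\end{theorem}

Two of the $P_i$ agree at only $O(p^m)$ points, so a set with no copy of the pattern with distinct entries has density $o(1)$.
For example, every dense subset of a large prime field contains non-degenerate copies of
\[
 \big\{xy^j + Q(y) : 0 \leq j \leq n,\ Q \in \mathcal{Q}\big\}
 \qquad\text{and}\qquad
 \big\{y^j(x + Q(y)) : 0 \leq j \leq n,\ Q \in \mathcal{Q}\big\},
\]
for any $n$ and any finite set $\mathcal{Q} \subseteq \ZZ[y]$ of polynomials vanishing at $1$.

\subsection{Asymptotic independence}

We say that a pattern is \emph{asymptotically independent} if
\[
 \big|\big\{(x,y) \in \FF_p^{1+m} : P_i(x,y) \in A_i \text{ for all } i\big\}\big| = \Big(\prod_{i=0}^k \frac{|A_i|}{p} + o(1)\Big)p^{1+m}
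\]
as $p \to \infty$, uniformly over all $A_0,\dotsc,A_k \subseteq \FF_p$.
Following Bourgain and Chang~\cite{BC}, Peluse~\cite{Pel} proved this, with a power saving, for $x, x+b_1(y),\dotsc,x+b_k(y)$ when the $b_i$ are linearly independent and vanish at $0$.
Kuca~\cite{Kuc} studied the role of algebraic relations in other polynomial progressions.

There are two evident obstructions.
An \emph{additive identity} is a relation
\[
 Q_0(P_0) + \dotsb + Q_k(P_k) = 0
\]
with $Q_i \in \QQ[z]$ not all constant.
A \emph{multiplicative identity} is a relation
\[
 R_0(P_0) \dotsb R_k(P_k) = S^\ell,
\]
where $\ell$ is prime, $S \in \QQ(x,y)$, and the $R_i$ are monic polynomials whose roots are integers, not all of them $\ell$-th powers.
We show that there are no others.

\begin{theorem}\label{thm:independence}
A sum-product pattern is asymptotically independent if and only if it satisfies no additive identity and no multiplicative identity.
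\end{theorem}

For instance, $x,\ y(x+y),\ y^2(x+2y),\dotsc,\ y^k(x+ky)$ is asymptotically independent for every $k$.
Indeed, the top coefficient in $x$ rules out an additive identity, and no two of the polynomials $P_i - \beta$ have the same root in $x$.

\subsection{The inverse theorem}

In their work on monochromatic quadruples $\{x,y,x+y,xy\}$, Green and Sanders~\cite{GS} showed that this pattern is controlled by products of quadratic phases and multiplicative characters.
We find the corresponding objects for all sum-product patterns.
An \emph{additive nilsequence} is a nilsequence on the cyclic group $\FF_p$, and a \emph{multiplicative nilsequence} is one on the cyclic group $\FF_p^\times$, extended by zero; see Section~\ref{sec:nil} for definitions.
Let $B_i$ be the set of constants $\beta$ such that
\begin{equation}\label{eq:centres}
 \frac{P_i(x,y) - \beta}{P_j(x,y) - \beta'} \text{ does not depend on $x$, for some $j \neq i$ and some constant $\beta'$.}
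\end{equation}
This says that $(\beta - b_i)y^{e_j} = (\beta' - b_j)y^{e_i}$, which forces $e_i \neq e_j$.
Comparing coefficients of $y^{e_j}$ shows that $B_i$ is a set of at most $k$ integers, whichever field of characteristic zero the constants are taken from.

\begin{theorem}\label{thm:inverse}
For every sum-product pattern and every $\delta > 0$ there is $C$ such that the following holds for all primes $p \geq C$.
Suppose that $f_0,\dotsc,f_k \colon \FF_p \to \mathbb{C}$ are bounded by $1$ and
\[
 \EE_{y \in \FF_p^m} \Big|\EE_{x \in \FF_p} \prod_{i=0}^k f_i(P_i(x,y))\Big| \geq \delta.
\]
Then for each $i$ there are an additive nilsequence $\Psi$ and multiplicative nilsequences $\phi_\beta$, all of complexity at most $C$, with
\[
 \Big|\EE_{z \in \FF_p} f_i(z)\Psi(z)\prod_{\beta \in B_i}\phi_\beta(z-\beta)\Big| \geq 1/C.
\]
\end{theorem}

The absolute value absorbs any function of $y$.
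Hence Theorem~\ref{thm:inverse} also applies to each entry of Hindman's pattern, which consists of all subset sums and subset products of $x_1,\dotsc,x_n$: take for $x$ a variable occurring in that entry.

The role of Weil's bound is played by the following extension of its qualitative form to nilsequences.

\begin{theorem}\label{thm:weil}
Fix $n$ and $C$.
Let $\Psi$ be an additive nilsequence and $\phi_1,\dotsc,\phi_n$ be multiplicative nilsequences, of complexity at most $C$, and let $\beta_1,\dotsc,\beta_n \in \FF_p$ be distinct.
Then, uniformly in these data,
\[
 \EE_{z \in \FF_p} \Psi(z)\prod_{j=1}^n \phi_j(z-\beta_j) = \EE\Psi \cdot \prod_{j=1}^n \EE\phi_j + o(1).
\]
\end{theorem}

The usual way to control a pattern is to remove its functions one at a time by the Cauchy--Schwarz inequality.
It relies on nilpotence to terminate.
In Section~\ref{sec:structure} we instead remove all functions but one in a single step.
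Each $P_i$ is invariant under a transformation of the $(x,y)$-plane, and these transformations generate an amenable group.
Along a F{\o}lner set, the invariant functions carry very little information, while a uniform function behaves like a sequence of independent random variables.
A union bound shows that the two cannot correlate.\footnote{This is an analytic relative of Tamari's counting argument for the Ore condition in group rings of amenable groups.}

To run this argument we need a class of structured functions over which both translations and dilations are mixing.
It is constructed in Section~\ref{sec:independence}, by an induction that also proves Theorem~\ref{thm:weil}.
Theorems~\ref{thm:independence} and~\ref{thm:szemeredi} are deduced in Sections~\ref{sec:counting} and~\ref{sec:szemeredi}.
The proofs use ultraproducts and give no explicit bounds.
They also use that the coefficient of $x$ in \eqref{eq:pattern} is a monomial.

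\section{Preliminaries}

\subsection{Ultraproducts}

Fix a sequence of primes tending to infinity and a non-principal ultrafilter.
Let $K$ be the ultraproduct of the corresponding fields, and write $p$ for the corresponding nonstandard prime.
The field $K$ has characteristic zero.
Ultraproducts of sets and functions are called \emph{internal}.

We equip $K^r$ with its Loeb probability measure and write $\EE$ for the integral.
By a \emph{function} we mean a bounded measurable complex function; it agrees almost everywhere with the standard part of an internal function.
Internal bijections preserve the measure, the zero set of a non-zero polynomial is null, and Fubini's theorem holds~\cite{Kei}.
For a $\sigma$-algebra $\cB$ on $K$, we write $f \perp \cB$ if $\EE(f \mid \cB) = 0$.
If $f$ also depends on parameters, this refers to the variable $z$ (or $x$), with the parameters fixed.

\subsection{Nilsequences}\label{sec:nil}

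A \emph{nilmanifold of degree at most $d$} is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice, with a rational filtration $G = G_0 = G_1 \supseteq \dotsb \supseteq G_{d+1} = \{1\}$ by closed connected subgroups; see~\cite{GT}.
A \emph{nilsequence of degree at most $d$} on $\ZZ/N\ZZ$ is a function $F(g(n)\Gamma)$, where $F$ is Lipschitz and $g$ is a polynomial sequence adapted to the filtration such that $g(n)\Gamma$ is $N$-periodic.
It is \emph{vertical} if $F$ transforms under $G_d$ by a character.

There are countably many filtered nilmanifolds; enumerate them and fix a smooth metric on each.
A nilsequence has \emph{complexity} at most $C$ if it comes from one of the first $C$ of them and $\|F\|_{\mathrm{Lip}} \leq C$.

Let $Z$ be $K$ or $K^\times$.
Both are ultraproducts of cyclic groups $\ZZ/N\ZZ$, and in this subsection we write both additively.
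A nilsequence on $Z$ is an ultralimit of nilsequences of bounded complexity.
Let $\cZ_d$ be the $\sigma$-algebra generated by those of degree at most $d$, and let $\cZ_\infty = \bigvee_d \cZ_d$.
Thus $\cZ_0$ is trivial and each $\cZ_d$ is translation-invariant.
We use the inverse theorem for the Gowers norms of Green, Tao and Ziegler~\cite{GTZ}, in the periodic form due to Manners~\cite{Man}, together with its standard converse.

\begin{theorem}\label{thm:gtz}
If $f \perp \cZ_d$, then $\|f\|_{U^{d+1}(Z)} = 0$.
Conversely, if $\|f\|_{U^{d+1}(Z)} = 0$, then $f$ is orthogonal to the restriction to $[N]$ of every nilsequence of degree at most $d$, periodic or not.
\end{theorem}

Expanding the norm and applying Cauchy--Schwarz gives $\EE_h\|f\,g(\cdot+h)\|_{U^s}^{2^s} \leq \|f\|_{U^{s+1}}^{2^s}\|g\|_\infty^{2^s}$.
Hence, for every function $g$,
\begin{equation}\label{eq:one-group}
 f \perp \cZ_\infty \quad\Longrightarrow\quad f(z)g(z+h) \perp \cZ_\infty \text{ for almost every } h.
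\end{equation}

Following Szegedy~\cite{Sze}, it is convenient to work with scalar higher-order characters.
For $d \geq 1$, a \emph{character of degree $d$} is a $\cZ_d$-measurable function $\chi$ of modulus one such that
\[
 \chi(z+h)\conj{\chi(z)} \qquad\text{and}\qquad \chi(qz)\conj{\chi(z)}^{\,q^d}
\]
are $\cZ_{d-1}$-measurable for every $h \in Z$ and every positive integer $q$.
It is \emph{trivial} if it is itself $\cZ_{d-1}$-measurable.

\begin{lemma}\label{lem:characters}
Let $d \geq 1$.
\begin{enumerate}[label=(\roman*)]
\item Every nilsequence of degree at most $d$ is a uniform limit of finite sums of vertical ones. Every vertical one is a character of degree $d$ times a $\cZ_{d-1}$-measurable function.
\item Every non-trivial character $\chi$ of degree $d$ satisfies $\chi \perp \cZ_{d-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion of (i) is Fourier expansion on the torus $G_d/(G_d \cap \Gamma)$.
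Let $\psi = F(g(\cdot)\Gamma)$ be vertical.
Using a partition of unity, choose Lipschitz functions $F_1,\dotsc,F_r$ with the same vertical character as $F$ and with no common zero, and let $\psi_j = F_j(g(\cdot)\Gamma)$.
The functions $|\psi_j|$ and $\psi\conj{\psi_j}$ come from $G/G_d$, so they are $\cZ_{d-1}$-measurable.

By the calculus of nilcharacters \cite[Appendix E]{GTZ}, each of the products $\psi_i(z+h)\conj{\psi_j(z)}$ and $\psi_i(qz)\prod_{l=1}^{q^d}\conj{\psi_{j_l}(z)}$ agrees on $[N]$ with a possibly non-periodic nilsequence of degree at most $d-1$.
By Theorem~\ref{thm:gtz} these products are $\cZ_{d-1}$-measurable.
Put $\chi(z) = \psi_j(z)/|\psi_j(z)|$, where $j$ is least with $\psi_j(z) \neq 0$.
Then $\chi$ is a character of degree $d$ and $\psi\conj\chi$ is $\cZ_{d-1}$-measurable.

For (ii), the function $\conj\chi\,\EE(\chi \mid \cZ_{d-1})$ is invariant under every translation, so it is constant by Fubini's theorem.
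If the constant is not zero, then $\chi$ is trivial.
\end{proof}

\subsection{The structured factor}

Write $\cA_d = \cZ_d(K)$ and $\cM_d = \cZ_d(K^\times)$, both viewed as $\sigma$-algebras on $K$.
Let $\cM_d^\beta$ be the translate of $\cM_d$ by $\beta \in K$.
We omit the index $d$ when it is $\infty$, and define
\[
 \cD_d = \cA \vee \bigvee_{\beta \in K}\cM_d^\beta, \qquad 0 \leq d \leq \infty.
\]
A \emph{basic function} of level $d$ is a product $\Psi(z)\prod_{j=1}^n\phi_j(z-\beta_j)$, where $\Psi$ is an additive nilsequence of any degree, the $\phi_j$ are multiplicative nilsequences of degree at most $d$, and the \emph{centres} $\beta_j$ are distinct.
Basic functions of level $d$ are closed under products, conjugation and invertible affine substitutions.
They span a dense subspace of $L^2(\cD_d)$, and $\cD_d$ is invariant under the affine group of $K$.

\begin{lemma}\label{lem:selection}
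Let $F_h(z)$ be a function of $(z,h) \in K \times K^r$.
The set of $h$ with $F_h \not\perp \cD_d$ is measurable.
If it is not null, then there are $\eps > 0$, an internal set $E$ of positive measure, and an internal family of basic functions $W_h$ of level $d$, bounded by $1$, with $\operatorname{Re}\EE_z F_h W_h \geq \eps$ for almost every $h \in E$.
\end{lemma}
\begin{proof}
Fix the number of centres and a bound on the complexity.
The corresponding basic functions form an internal family, so the supremum of their correlations with an internal representative of $F_h$ is an internal function of $h$.
There are only countably many such families.
\end{proof}

The same proof applies if we restrict the number or position of the centres, or require $\Psi$ to be vertical of a given degree.
We always put $W_h = 0$ for $h \notin E$.

\subsection{Equidistribution}

A \emph{nil-map} $\pi \colon K^r \to G/\Gamma$ is the standard part of $g(n)\Gamma$, where $g$ is an internal polynomial sequence of bounded degree in $r$ variables and $g(n)\Gamma$ is $p$-periodic in each variable.
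It is \emph{equidistributed} if it sends Loeb measure to Haar measure.
Multiplicative nil-maps $K^\times \to G/\Gamma$ are defined in the same way.
The next lemma is in the spirit of Candela and Sisask~\cite{CS}.

\begin{lemma}\label{lem:equi}
Let $\pi \colon K^r \to G/\Gamma$ be a nil-map.
\begin{enumerate}[label=(\roman*)]
\item If $\pi$ is not equidistributed, then there is a continuous homomorphism $\eta \colon G \to \RR$ with $\eta(\Gamma) = \ZZ$ such that $\eta \circ g$ is constant modulo $1$.
\item There is a compact orbit $Y$ of a closed connected subgroup of $G$ that contains \emph{every} value of $\pi$, and $\pi$ is an equidistributed nil-map into $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), apply the quantitative Leibman theorem of Green and Tao \cite[Theorem 8.6]{GT} on the cube $[p^2]^r$.
It gives $\eta$ with $\eta(\Gamma) = \ZZ$ and a standard integer $q \geq 1$ such that every non-constant Taylor coefficient $a$ of $\eta \circ g$ has $\|qa\|_{\RR/\ZZ} = O(p^{-2})$.
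Suppose that some such $a$ is not an integer, and take one of highest degree.
Periodicity implies that $pa$ is an integer.
Then $qa$ is an integer, and hence so is $a$, a contradiction.

For (ii), we induct on $\dim G$ and may assume that $\pi$ is not equidistributed.
After multiplying $g$ on the right by an element of the lattice, $g(0)$ is bounded.
Take $\eta$ from (i) and $\gamma \in \Gamma$ with $\eta(\gamma) = 1$.
The polynomial $R(n) = \eta(g(n)) - \eta(g(0))$ is integer-valued.
Thus $g'(n) = g(0)^{-1}g(n)\gamma^{-R(n)}$ is a polynomial sequence of bounded degree in $\ker\eta$, and $g(n)\Gamma = g(0)g'(n)\Gamma$.
Apply the induction hypothesis to $g'$ and translate by the standard part of $g(0)$.
\end{proof}

\subsection{Supersaturation}

We need one standard consequence of the hypergraph removal lemma~\cite{Gow,NRS,RS}.

\begin{proposition}\label{prop:corners}
For every $k$ and $\alpha > 0$ there is $c(k,\alpha) > 0$ such that the following holds.
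If $\psi_0,\dotsc,\psi_k \colon Z' \to Z$ are homomorphisms of finite commutative groups and $F \colon Z \to [0,1]$ has mean at least $\alpha$, then $\EE_{z \in Z,\, t \in Z'}\prod_{i} F(z+\psi_i(t)) \geq c(k,\alpha)$.
\end{proposition}

This is the counting version of the corners theorem in $(Z')^k$, applied to the functions $(t_1,\dotsc,t_k) \mapsto F(z + \sum_{i \geq 1}(\psi_i - \psi_0)(t_i))$ and averaged over $z$.

\section{Independence of nilsequences}\label{sec:independence}

For $0 \leq d \leq \infty$, consider the following two statements.
\begin{itemize}[leftmargin=4em]
\item[$(\mathrm I_d)$] The $\sigma$-algebras $\cA$ and $\cM_d^\beta$, $\beta \in K$, are jointly independent.
\item[$(\mathrm T_d)$] If $f \perp \cD_d$ and $g$ is any function, then $f(z)g(z+h) \perp \cD_d$ for almost every $h$.
\end{itemize}
We show that $(\mathrm I_d)$ implies $(\mathrm T_d)$, and that together they imply $(\mathrm I_{d+1})$.
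We then prove the analogue of $(\mathrm T_\infty)$ for dilations.

\subsection{A single centre}

The first lemma uses dilation by small integers, as in the orthogonality criterion of Daboussi and K\'atai; compare Frantzikinakis and Host~\cite{FH}.

Fix $s \geq 1$.
The \emph{symbol} of a character of degree $s$ on $(K,+)$ is its class modulo trivial characters.
Symbols form a commutative group, which we write additively.
If $\chi$ has symbol $\sigma$ and $\lambda \in K^\times$, write $\sigma \circ \lambda$ for the symbol of $\chi(\lambda z)$.
For positive integers $q$ we have $\sigma \circ q = q^s\sigma$.
As dilation is invertible, the symbols form a vector space over $\QQ$, and this formula holds for all positive rationals $q$.

\begin{lemma}\label{lem:single}
The $\sigma$-algebras $\cA$ and $\cM$ are independent.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:characters} and Theorem~\ref{thm:gtz}, it suffices to show that $\|f\|_{U^n(K^\times)} = 0$ for all $n$ when $f = \chi g$, where $\chi$ has degree $s$ and symbol $\sigma \neq 0$, and $g$ is $\cA_{s-1}$-measurable.
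Write $\Delta_\lambda F(z) = F(\lambda z)\conj{F(z)}$.
For every function $F$ and positive integer $L$,
\[
 \EE_\lambda\EE_z\Delta_\lambda F = |\EE F|^2 \leq \EE_z\big|\EE_{q \in [L]}F(qz)\big|^2 = \EE_{q,r \in [L]}\EE_z\Delta_{q/r}F.
\]
Applying this in each of the $n$ directions gives
\[
 \|f\|_{U^n(K^\times)}^{2^n} \leq \EE_{q,r \in [L]^n}\EE_z\Delta_{q_1/r_1}\dotsb\Delta_{q_n/r_n}f.
\]
The integrand is an $\cA_{s-1}$-measurable function times a character with symbol $\prod_j((q_j/r_j)^s - 1)\sigma$.
Its mean vanishes unless $q_j = r_j$ for some $j$.
Let $L \to \infty$.
\end{proof}

\subsection{Mixing under translations}

Let $T$ be either the group of translations $z \mapsto z+h$ or the group of dilations $z \mapsto \lambda z$, with its Loeb measure.
Call $\beta \in K$ \emph{mobile} if it is not fixed by $T$.
The next lemma removes the mobile centres from a correlation.

\begin{lemma}\label{lem:absorb}
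Assume $(\mathrm I_d)$, and suppose that $f(z)g(\gamma z) \not\perp \cD_d$ for a non-null set of $\gamma \in T$.
Then there are $\cD_d$-measurable functions $V$ and $V'$ such that, for a non-null set of $\gamma$, the function $(fV)(z)(gV')(\gamma z)$ correlates with a basic function of level $d$ that has no mobile centre.
\end{lemma}
\begin{proof}
Let $n$ be least such that, for some $\cD_d$-measurable $V, V'$ and a non-null set of $\gamma$, there is correlation with a basic function having at most $n$ mobile centres.
Replace $f$ and $g$ by $fV$ and $gV'$, and suppose that $n \geq 1$.
Lemma~\ref{lem:selection} gives a set $E$ and basic functions $W_\gamma$, with exactly $n$ mobile centres, such that
\begin{equation}\label{eq:absorb}
 \operatorname{Re}\EE_z f(z)g(\gamma z)W_\gamma(z) \geq \eps \qquad\text{for almost every } \gamma \in E.
\end{equation}
Let $\Phi_\gamma$ be the factor of $W_\gamma$ at one of its mobile centres $\beta(\gamma)$.

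Say that a map on $E$ is \emph{diffuse} if it takes each value on a null set.
If $\beta(\gamma)$ is not diffuse, shrink $E$ to make it constant; then $\gamma\beta(\gamma)$ is diffuse, since the centre is mobile.
The substitution $z \mapsto \gamma^{-1}z$ exchanges the roles of $f$ and $g$, and of $\beta(\gamma)$ and $\gamma\beta(\gamma)$.
So we may assume that $\gamma\beta(\gamma)$ is diffuse, and that $\beta(\gamma)$ is either diffuse or constant.

We now modify $\Phi_\gamma$.
If $\beta(\gamma)$ is diffuse, subtract from $\Phi_\gamma$ its mean.
If $\beta(\gamma) = \beta$ is constant, choose a countably generated $\sigma$-algebra $\cP \subseteq \cM_d^\beta$ that maximises $\EE_{\gamma \in E}\|\EE(\Phi_\gamma \mid \cP)\|_2^2$, and subtract $\EE(\Phi_\gamma \mid \cP)$.
The maximum is attained because countable joins are allowed.
By maximality, each fixed $\cM_d^\beta$-measurable function is orthogonal to the new $\Phi_\gamma$ for almost every $\gamma$.

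In both cases \eqref{eq:absorb} still holds.
Indeed, if $\Phi_\gamma$ is replaced by a fixed $\cD_d$-measurable function, then that function can be absorbed into $f$, and the average in \eqref{eq:absorb} vanishes for almost every $\gamma$ by the minimality of $n$.
The functions we subtracted lie in a fixed separable subspace of $L^2(\cD_d)$, so they too contribute zero for almost every $\gamma$.

The map $(z,\gamma) \mapsto (z,\gamma z)$ identifies $K \times T$ with $K^2$ up to null sets.
We average \eqref{eq:absorb} over $\gamma$ and apply Cauchy--Schwarz twice, to remove $f$ and $g$.
This gives
\begin{equation}\label{eq:box}
 \EE_{\gamma,\gamma',\delta \in T}\,\EE_z\, W_\gamma(z)\,\conj{W_{\gamma'}(z)}\,\conj{W_{\gamma\delta^{-1}}(\delta z)}\,W_{\gamma'\delta^{-1}}(\delta z) > 0.
\end{equation}
By $(\mathrm I_d)$, the average over $z$ factors as a product over the centres, times an additive term.
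Consider the centre $\beta(\gamma)$.
It is a centre of the third function only if $\gamma\beta(\gamma)$ belongs to a finite set determined by $\gamma\delta^{-1}$.
This is a null event, since $\gamma$ and $\gamma\delta^{-1}$ are independent.
It is a centre of the fourth function only if $\delta\beta(\gamma)$ belongs to a finite set determined by $\gamma'\delta^{-1}$.
This is also null, since $\gamma$, $\gamma'\delta^{-1}$ and $\delta$ are independent.

If $\beta(\gamma)$ is diffuse, it is almost never a centre of the second function either, and it contributes the factor $\EE\Phi_\gamma = 0$.
If it is constant, it contributes $\EE\Phi_\gamma\conj{\Phi_{\gamma'}}$, which vanishes for almost every pair $(\gamma,\gamma')$.
Both cases contradict \eqref{eq:box}.
\end{proof}

\begin{corollary}\label{cor:IT}
For every $0 \leq d \leq \infty$, $(\mathrm I_d)$ implies $(\mathrm T_d)$.
\end{corollary}
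\begin{proof}
For translations every centre is mobile.
If $(\mathrm T_d)$ fails for $f$ and $g$, then Lemma~\ref{lem:absorb} and \eqref{eq:one-group} give $fV \not\perp \cA$ for some $\cD_d$-measurable $V$.
This contradicts $f \perp \cD_d$.
\end{proof}

Bergelson's PET induction~\cite{Ber} extends $(\mathrm T_d)$ to polynomial shifts.

\begin{lemma}\label{lem:pet}
Assume $(\mathrm T_d)$.
Let $n \geq 1$, let $t_1,\dotsc,t_n \in K[y]$ be polynomials in one variable with non-constant pairwise differences, and let $f_1,\dotsc,f_n \perp \cD_d$.
Then $\prod_j f_j(z+t_j(y)) \perp \cD_d$ for almost every $y$.
\end{lemma}
\begin{proof}
Since $\cD_d$ is translation-invariant, we may assume that $t_1 = 0$.
Let $w_l$ be the number of distinct leading coefficients among those of $t_2,\dotsc,t_n$ that have degree $l$.
We induct on the weight $(\dotsc,w_2,w_1)$, ordered lexicographically.
The case $n = 1$ is trivial, so let $n \geq 2$ and let $t_2$ have least degree among $t_2,\dotsc,t_n$.

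Suppose that the conclusion fails.
Choose $W_y$ by Lemma~\ref{lem:selection}, average over $y$, and apply Cauchy--Schwarz in $z$ to remove $f_1$.
As $W_y\conj{W_{y+h}}$ is $\cD_d$-measurable, we find that
\[
 \prod_{j \geq 2} f_j(z+t_j(y))\conj{f_j(z+t_j(y+h))} \not\perp \cD_d
\]
for a non-null set of pairs $(y,h)$.
If $t_j$ is linear with slope $a_j$, merge its two factors into the single function $f_j(z)\conj{f_j(z+a_jh)}$, evaluated at $z+t_j(y)$.
For almost every $h$, the merged functions are orthogonal to $\cD_d$ by $(\mathrm T_d)$, and the remaining polynomials in $y$ have non-constant pairwise differences.
Subtracting $t_2(y)$ from all of them lowers $w_{\deg t_2}$ by one and leaves the higher $w_l$ unchanged.
This contradicts the induction hypothesis.
\end{proof}

\subsection{Several centres}

Dilating a multiplicative character of degree $d$ changes it only by a term of lower degree.
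So a correlation at the centres $\beta_j$ gives one at the centres $\beta_j h$ for every $h \neq 0$, and this supplies the free variable that Lemma~\ref{lem:pet} needs.

\begin{proposition}\label{prop:IT}
The statements $(\mathrm I_d)$ and $(\mathrm T_d)$ hold for all $0 \leq d \leq \infty$.
\end{proposition}
\begin{proof}
The statement $(\mathrm I_0)$ is trivial, and $(\mathrm I_\infty)$ follows from the finite cases.
By Corollary~\ref{cor:IT}, it remains to deduce $(\mathrm I_d)$ from $(\mathrm I_{d-1})$ and $(\mathrm T_{d-1})$.

We first claim that a non-trivial character $\chi$ of degree $d$ on $K^\times$ satisfies $\chi \perp \cD_{d-1}$.
The space $L^2(\cD_{d-1})$ is spanned by products $\phi W$, where $\phi$ is $\cM_{d-1}$-measurable and $W(z) = \Psi(z)\prod_{j=1}^n\phi_j(z-\beta_j)$ is basic of level $d-1$, with $\beta_j \neq 0$ and $\EE\phi_j = 0$.
If $n = 0$, then $\EE\chi\phi W = \EE\chi\phi \cdot \EE W = 0$ by Lemmas~\ref{lem:single} and~\ref{lem:characters}.
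Let $n \geq 1$.
For almost every $\lambda_1,\dotsc,\lambda_s$, the $2^sn$ centres occurring in $\Delta_{\lambda_1}\dotsb\Delta_{\lambda_s}W$ are distinct, so this function has mean zero by $(\mathrm I_{d-1})$.
Hence all multiplicative Gowers norms of $W$ vanish, and $W \perp \cM$.
This proves the claim.

Next, let $n \geq 1$, let $\chi_1,\dotsc,\chi_n$ be non-trivial characters of degree $d$ on $K^\times$, and let $\beta_1,\dotsc,\beta_n$ be distinct.
We claim that
\begin{equation}\label{eq:several}
 \prod_j\chi_j(z-\beta_j) \perp \cD_{d-1}.
\end{equation}
If not, substituting $z/h$ for $z$ shows that $\prod_j\chi_j((z-\beta_jh)/h) \not\perp \cD_{d-1}$ for every $h \neq 0$.
Since $\chi_j(z/h)\conj{\chi_j(z)}$ is $\cM_{d-1}$-measurable, it follows that $\prod_j\chi_j(z-\beta_jh) \not\perp \cD_{d-1}$ for every $h \neq 0$.
This contradicts the first claim and Lemma~\ref{lem:pet}.

Finally, we must show that $\EE_z\Psi(z)\prod_j\phi_j(z-\beta_j) = \EE\Psi\prod_j\EE\phi_j$ for basic functions of level $d$.
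By Lemma~\ref{lem:characters}, we may assume that each $\phi_j$ is a character of degree $d$ times an $\cM_{d-1}$-measurable function.
If all these characters are trivial, we use $(\mathrm I_{d-1})$.
Otherwise both sides vanish, by \eqref{eq:several}.
\end{proof}

Theorem~\ref{thm:weil} follows, since the ultralimit of a sequence of counterexamples would contradict $(\mathrm I_\infty)$.

\subsection{Mixing under dilations}

For dilations, Lemma~\ref{lem:absorb} leaves an additive nilsequence that depends on $\lambda$.
Its symbol behaves like a cocycle in $\lambda$.
As in Sah's lemma in group cohomology, we can split it because the rationals act on symbols by non-trivial scalars.

\begin{proposition}\label{prop:dilation}
If $f \perp \cD$ and $g$ is any function, then $f(z)g(\lambda z) \perp \cD$ for almost every $\lambda$.
\end{proposition}
\begin{proof}
Suppose not.
By Lemma~\ref{lem:absorb}, after multiplying $f$ and $g$ by $\cD$-measurable functions, we have $f(z)g(\lambda z) \not\perp \cA_s \vee \cM$ for some $s$ and a non-null set of $\lambda$.
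Choose the multipliers so that $s$ is as small as possible, and so that $|f|,|g| \leq 1$.
We still have $f \perp \cD$, so \eqref{eq:one-group} in $K^\times$ shows that $s \geq 1$.

Put $\cB = \cA_{s-1} \vee \cM$.
By Lemmas~\ref{lem:characters} and~\ref{lem:single}, the spaces $\chi L^2(\cB)$ attached to different symbols of degree $s$ are orthogonal.
Hence, for every function $F$, the set $\Spec F$ of symbols of those $\chi$ with $F\conj\chi \not\perp \cB$ is countable.
Let $S$ be the $\QQ$-span of all the sets
\[
 \Spec\big(g(qz)\conj{g(rz)}\big) \qquad\text{and}\qquad \Spec\big(f(z/q)\conj{f(z/r)}\big),
\]
where $q$ and $r$ are positive integers.
Then $S$ is countable.

By Lemmas~\ref{lem:characters} and~\ref{lem:selection}, there are $\eps > 0$ and a set $E$ of measure $\mu > 0$ such that, for each $\lambda \in E$,
\[
 \big|\EE_z f(z)g(\lambda z)\conj{\chi_\lambda(z)}B_\lambda(z)\big| \geq \eps.
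\]
Here $\chi_\lambda$ is a character of degree $s$, with symbol $\sigma(\lambda)$, and $B_\lambda$ is $\cB$-measurable and bounded by $1$.
Let $L$ be a large integer.
For a non-null set of $\lambda$, there are at least $\mu L/2$ values of $q \in [L]$ with $q\lambda \in E$.
Fix such a $\lambda$, and for these $q$ put
\[
 v_q(z) = g(q\lambda z)\,(\conj{\chi_{q\lambda}}B_{q\lambda})(z), \qquad v'_q(z) = (f\conj{\chi_{q\lambda}}B_{q\lambda})(z/q).
\]
Each $v_q$ has correlation at least $\eps$ with $\conj{f(z)}$, and each $v'_q$ has correlation at least $\eps$ with $\conj{g(\lambda z)}$.
By Bessel's inequality, neither family contains more than $\eps^{-2}$ pairwise orthogonal members.
If $L$ is large enough, Ramsey's theorem therefore gives $q \neq r$ with both $\langle v_q,v_r\rangle \neq 0$ and $\langle v'_q,v'_r\rangle \neq 0$.
This means that
\[
 \sigma(q\lambda) - \sigma(r\lambda) \in S \circ \lambda, \qquad q^{-s}\sigma(q\lambda) - r^{-s}\sigma(r\lambda) \in S.
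\]
Eliminating $\sigma(r\lambda)$ gives $\sigma(q\lambda) \in S + S \circ \lambda = S + S \circ (q\lambda)$.

Since $S$ is countable, there are fixed symbols $\tau$ and $\tau'$ such that the set of $\lambda \in E$ with $\sigma(\lambda) = \tau + \tau' \circ \lambda$ is not null.
Let $\chi$ and $\chi'$ be characters with these symbols.
For all such $\lambda$ we have $(f\conj\chi)(z)(g\conj{\chi'})(\lambda z) \not\perp \cB$, contrary to the minimality of $s$.
\end{proof}

\begin{corollary}\label{cor:monomials}
Let $n \geq 1$, let $\alpha_1,\dotsc,\alpha_n$ be distinct Laurent monomials in $\theta \in (K^\times)^r$, and let $f_1,\dotsc,f_n \perp \cD$.
Then $\prod_j f_j(\alpha_j(\theta)z) \perp \cD$ for almost every $\theta$.
\end{corollary}
\begin{proof}
By invariance of $\cD$ we may assume that $\alpha_1 = 1$, which settles the case $n = 1$.
If the conclusion fails for some $n \geq 2$, remove $f_1$ by Cauchy--Schwarz as in Lemma~\ref{lem:pet}.
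We find that $\prod_{j \geq 2}f_{j,\lambda}(\alpha_j(\theta)z) \not\perp \cD$ for a non-null set of $(\theta,\lambda)$, where $f_{j,\lambda}(z) = f_j(z)\conj{f_j(\alpha_j(\lambda)z)}$.
The value $\alpha_j(\lambda)$ is uniformly distributed on a subgroup of finite index in $K^\times$.
So $f_{j,\lambda} \perp \cD$ for almost every $\lambda$ by Proposition~\ref{prop:dilation}, and we conclude by induction on $n$.
\end{proof}

\section{Structure theorem}\label{sec:structure}

The main technical result is that $\cD$ controls every sum-product pattern.

\begin{theorem}\label{thm:structure}
Let $P_0,\dotsc,P_k$ be a sum-product pattern, where we allow $b_i \in K[y]$.
If at least one of the functions $f_0,\dotsc,f_k$ is orthogonal to $\cD$, then $\prod_i f_i(P_i(x,y)) \perp \cD$ for almost every $y$.
\end{theorem}
\begin{proof}
\emph{Reductions.}
Choose positive integers $a_1,\dotsc,a_m$ such that the substitution $y_j = t^{a_j}$ keeps distinct all monomials in $y$ that occur in the pattern.
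For fixed $y \in (K^\times)^m$, the polynomials $y^{-e_i}P_i(x,y_1t^{a_1},\dotsc,y_mt^{a_m})$ form a sum-product pattern in $(x,t)$.
By Fubini's theorem and the invariance of $\cD$, it therefore suffices to treat $m = 1$.
Translating each $f_i$, we may assume that $b_i(0) = 0$.

Split each $f_i$ into $\EE(f_i \mid \cD)$ and a function orthogonal to $\cD$.
For $y \neq 0$, the function $\EE(f_i \mid \cD)(P_i(x,y))$ is $\cD$-measurable in $x$, so it may be dropped from the product.
Thus we may assume that all $f_i$ are orthogonal to $\cD$.
The case $k = 0$ is then clear.
Let $k \geq 1$ and order the pattern so that $e_k$ is the largest exponent.

From now on we use only that $f = f_k$ is orthogonal to $\cD$.
By linearity and approximation, we may assume that $f$ takes values in $[-1,1]$ and that $f_0,\dotsc,f_{k-1}$ take values in $\{0,1\}$.
We use $z = P_k(x,y)$ and $y$ as coordinates.
Then
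\[
 P_i = y^{-d_i}(z - c_i(y)), \qquad d_i = e_k - e_i \geq 0, \qquad c_i = b_k - y^{d_i}b_i \in yK[y],
\]
and $c_i \neq 0$ whenever $i < k$ and $d_i = 0$.
Suppose that the theorem fails.
By Lemma~\ref{lem:selection}, there is a function $W(z,y)$ with values in $[-1,1]$, which is $\cD$-measurable in $z$ for every $y$, such that
\begin{equation}\label{eq:delta}
 \delta = \EE_{z,y}\,XJ > 0, \qquad\text{where}\quad X = f(z)W(z,y), \quad J = \prod_{i<k}f_i(P_i).
\end{equation}

\emph{The group.}
Let $\theta_0,\dotsc,\theta_{k-1}$ be indeterminates and $R = K[\theta_0^{\pm1},\dotsc,\theta_{k-1}^{\pm1}]$.
For $i < k$, the map
\[
 S_i(z,y) = \big(\theta_i^{d_i}(z - c_i(y)) + c_i(\theta_iy),\ \theta_iy\big)
\]
has infinite order and satisfies $P_i \circ S_i = P_i$.
Let $\cH$ be the group generated by these maps.
Every $u \in \cH$ has the form
\[
 u(z,y) = \big(\alpha_u(z + t_u(y)),\ \lambda_uy\big), \qquad \lambda_u = \prod_i\theta_i^{n_i}, \quad \alpha_u = \prod_i\theta_i^{d_in_i}, \quad t_u \in yR[y].
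\]
The homomorphism $u \mapsto (n_i) \in \ZZ^k$ has commutative kernel, so $\cH$ is solvable and hence amenable.

We claim that $u$ is determined by the pair $(\alpha_u,t_u)$.
If $u$ and $u'$ have the same first coordinate, then $u \circ u'^{-1}$ has first coordinate $z$.
So it suffices to show that $\alpha_u = 1$ and $t_u = 0$ force $n_i = 0$ for all $i$.
This is clear when $d_i > 0$.
When $d_i = 0$, set $\theta_j = 1$ for all $j \neq i$.
This sends each such $S_j$ to the identity, and so sends $u$ to $S_i^{n_i}$, whose first coordinate is $z + c_i(\theta_i^{n_i}y) - c_i(y)$.
As $c_i$ is not constant, $n_i = 0$.

Let $\eta > 0$.
By amenability there is a finite non-empty set $U \subseteq \cH$ with $|S_iU \setminus U| \leq \eta|U|$ for all $i < k$.
Each coset $\langle S_i\rangle u$ that meets $U$ contains an element of $S_iU \setminus U$.
Therefore
\begin{equation}\label{eq:few}
 \text{for each $i < k$, there are at most $\eta|U|$ distinct maps $P_i \circ u$ with $u \in U$.}
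\end{equation}

\emph{Vanishing of moments.}
We now give $\theta$ a value in $(K^\times)^k$.
By Corollary~\ref{cor:monomials}, almost every value has the following two properties: distinct polynomials $t_u$ with $u \in U$ remain distinct, and $\prod_{\alpha \in M}f(\alpha z) \perp \cD$ for every non-empty set $M$ of the monomials $\alpha_u$ with $u \in U$.
Fix such a value.
Each $u$ is then a measure-preserving bijection of $K \times K^\times$.
Put $X_u = X \circ u$ and $J_u = J \circ u$.

Let $I \subseteq U$ be non-empty, and group its elements according to $t_u$.
Then $\prod_{u \in I}X_u$ is a function that is $\cD$-measurable in $z$, multiplied by
\[
 \prod_t F_t(z+t(y)), \qquad\text{where}\quad F_t(z) = \prod_{u \in I,\ t_u = t}f(\alpha_uz).
\]
By the claim, the monomials in each $F_t$ are distinct, so $F_t \perp \cD$.
Distinct elements of $yK[y]$ have non-constant difference.
Hence Lemma~\ref{lem:pet} gives
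\begin{equation}\label{eq:moments}
 \EE_{z,y}\prod_{u \in I}X_u = 0 \qquad\text{for every non-empty } I \subseteq U.
\end{equation}

\emph{The union bound.}
We argue as in Azuma's inequality~\cite{Azu}.
For $|a| \leq 1$ we have $e^{\delta a} \leq \cosh\delta + a\sinh\delta$.
Expanding the product and using \eqref{eq:moments}, we obtain for each fixed $\xi \in \{0,1\}^U$ that
\[
 \EE\exp\Big(\delta\sum_{u \in U}\xi_uX_u\Big) \leq (\cosh\delta)^{|U|} \leq e^{\delta^2|U|/2}.
\]
By \eqref{eq:few}, the vector $(J_u(z,y))_{u \in U}$ takes at most $2^{k\eta|U|}$ values as $(z,y)$ varies.
By \eqref{eq:delta}, $\EE X_uJ_u = \delta$ for every $u$.
Jensen's inequality now gives
\[
 e^{\delta^2|U|} \leq \EE\exp\Big(\delta\sum_{u \in U}J_uX_u\Big) \leq 2^{k\eta|U|}e^{\delta^2|U|/2}.
\]
Thus $\delta^2 \leq 2k\eta\log 2$, which is false for small $\eta$.
\end{proof}

To identify the relevant centres, define the Laurent polynomials
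\[
 s_{i,\beta}(y) = y^{-e_i}(\beta - b_i(y)), \qquad\text{so that}\qquad P_i - \beta = y^{e_i}(x - s_{i,\beta}(y)).
\]
By \eqref{eq:centres}, $s_{i,\beta}$ equals some $s_{j,\beta'}$ with $(j,\beta') \neq (i,\beta)$ if and only if $\beta \in B_i$.
Let $B \subseteq K$ be finite and let $f_i(z) = \Psi_i(z)\prod_{\beta \in B}\phi_{i,\beta}(z-\beta)$ be basic functions.
Introduce one variable $w_s \in K^\times$ for each distinct Laurent polynomial $s$ among the $s_{i,\beta}$ with $\beta \in B$.
For almost every $y$ these Laurent polynomials take distinct values, and then $(\mathrm I_\infty)$ gives
\begin{equation}\label{eq:fibre}
 \EE_x\prod_i f_i(P_i) = \Big(\EE_x\prod_i\Psi_i(P_i)\Big)\Big(\EE_w\prod_{i,\beta}\phi_{i,\beta}(y^{e_i}w_{s_{i,\beta}})\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
The ultralimit of a sequence of counterexamples gives functions on $K$ with $\EE_y|\EE_x\prod_jf_j(P_j)| > 0$ and $f_i \perp \cA \vee \bigvee_{\beta \in B_i}\cM^\beta$ for some $i$.
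By Theorem~\ref{thm:structure}, we may replace each $f_j$ by $\EE(f_j \mid \cD)$.
By $(\mathrm I_\infty)$, the function $f_i$ then lies in the closed span of the basic functions that have a factor of mean zero at some centre $\beta \notin B_i$.

Approximating one function at a time, we may assume that all $f_j$ are basic and that $f_i$ has such a factor.
The variable $w_{s_{i,\beta}}$ occurs in only that factor of \eqref{eq:fibre}.
So \eqref{eq:fibre} vanishes for almost every $y$, a contradiction.
\end{proof}

\section{Asymptotic independence}\label{sec:counting}

Averaging \eqref{eq:fibre} over $y$ separates the additive and multiplicative parts completely.

\begin{proposition}\label{prop:counting}
For basic functions $f_i$ as in \eqref{eq:fibre}, we have
\begin{equation}\label{eq:counting}
 \EE_{x,y}\prod_if_i(P_i) = \Big(\EE_{x,y}\prod_i\Psi_i(P_i)\Big)\Big(\EE_{v,w}\prod_{i,\beta}\phi_{i,\beta}(v^{e_i}w_{s_{i,\beta}})\Big),
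\end{equation}
where $v$ ranges over $(K^\times)^m$.
\end{proposition}
\begin{proof}
Fix $x$ and $w$.
In each variable $y_j$ separately, the first product on the right of \eqref{eq:fibre} is an additive nilsequence and the second is a multiplicative nilsequence.
By Lemma~\ref{lem:single}, we may replace $y_j$ in the second product by an independent variable $v_j$ without changing the average.
Do this for $j = 1,\dotsc,m$ in turn.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:independence}]
By multilinearity, asymptotic independence is equivalent to the estimate $\EE\prod_if_i(P_i) = \prod_i\EE f_i + o(1)$ for all functions on $\FF_p$ bounded by $1$.
Given an additive identity, clear denominators and take $f_i(z) = \exp(2\pi\sqrt{-1}\,Q_i(z)/p)$.
Given a multiplicative identity, take $p \equiv 1 \pmod\ell$ and $f_i = \chi \circ R_i$, where $\chi$ is a Dirichlet character of order $\ell$.
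In both cases the average is $1 + o(1)$, while some $f_i$ has mean $o(1)$ by Weil's bound.

Conversely, suppose that there is no identity of either kind.
It suffices to show that $\EE\prod_if_i(P_i) = \prod_i\EE f_i$ for all functions on every ultraproduct $K$.
By Theorem~\ref{thm:structure} and approximation, we may assume that the $f_i$ are basic.
By $(\mathrm I_\infty)$, it is then enough to show that each factor in \eqref{eq:counting} is the product of the means of its terms.

For the additive factor, Lemma~\ref{lem:equi} lets us write $\Psi_i$ as a continuous function of an equidistributed nil-map $\pi_i$, given by a sequence $g_i$.
Suppose that $(\pi_i(P_i))_i$ is not equidistributed in the product of the nilmanifolds.
Then there are homomorphisms $\eta_i$, integer-valued on the lattices and not all zero, such that $\sum_i\eta_i(g_i(P_i))$ is constant modulo $1$.
Each $\eta_i \circ g_i$ is a polynomial of bounded degree that is $p$-periodic modulo $1$.
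Up to a constant, it therefore equals $Q_i/p$ modulo $1$ for some $Q_i \in K[z]$.
If $\eta_i \neq 0$ then $Q_i$ is not constant, as $\pi_i$ is equidistributed.
So $\sum_iQ_i(P_i)$ is constant in $K[x,y]$.
This is a linear condition with rational coefficients on the $Q_i$, so there is an additive identity over $\QQ$, a contradiction.

For the multiplicative factor, consider the homomorphism $(v,w) \mapsto (v^{e_i}w_{s_{i,\beta}})_{i,\beta}$.
If the rows of its exponent matrix are linearly independent modulo every prime, then the matrix has an integer right inverse.
The homomorphism is then surjective, so it preserves the measure, as required.
Otherwise there are a prime $\ell$ and integers $0 \leq n_{i,\beta} < \ell$, not all zero, such that
\[
 \sum_{i,\beta}n_{i,\beta}e_i \equiv 0 \qquad\text{and}\qquad \sum_{(i,\beta)\,:\,s_{i,\beta} = s}n_{i,\beta} \equiv 0 \pmod\ell \quad\text{for every } s.
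\]
The second condition gives $n_{i,\beta} = 0$ unless $\beta \in B_i \subseteq \ZZ$.
Hence $\prod_{i,\beta}(P_i-\beta)^{n_{i,\beta}}$ is an $\ell$-th power in $\QQ(x,y)$, which is a multiplicative identity.
\end{proof}

\section{Sets without sum-product patterns}\label{sec:szemeredi}

In this section we assume that $P_i(x,\one) = x$ for all $i$.
The multiplicative factor in \eqref{eq:counting} will be handled by Proposition~\ref{prop:corners}.
For the additive factor we localise near the diagonal of a nilmanifold, as in Bergelson, Leibman and Lesigne~\cite{BLL} and Green and Tao~\cite{GTreg}.
We need the localising weight to leave each $P_i$ exactly uniform.

\begin{lemma}\label{lem:weight}
Let $\pi \colon K \to X = G/\Gamma$ be an equidistributed nil-map and let $\eta > 0$.
There is a weight $\omega(x,y) \geq 0$, which is a continuous function of $(\pi(P_0),\dotsc,\pi(P_k))$, such that:
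\begin{enumerate}[label=(\roman*)]
\item $\omega$ vanishes unless the points $\pi(P_i)$ are within distance $\eta$ of each other;
\item $\EE_{x,y}\,\omega\,g(P_i) = \EE g$ for every $i$ and every function $g$ on $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:equi}, the nil-map $(\pi(P_i))_i$ takes all its values in a compact orbit $Y \subseteq X^{k+1}$ of a connected group $H \leq G^{k+1}$, and its distribution is the Haar measure $\mu_Y$.
Taking $y = \one$ shows that $Y$ contains the diagonal of $X^{k+1}$.
Let $\mu_\Delta$ be the Haar measure of the diagonal.
Let $\kappa$ be a continuous probability density on $H$, supported near the identity, and put
\[
 \nu = \int_H \kappa(h)\,h_*\mu_\Delta\,dh.
\]
The measure $\nu$ has a continuous density $\Omega$ with respect to $\mu_Y$, which we extend continuously to $X^{k+1}$.
Put $\omega = \Omega((\pi(P_i))_i)$.
Then (i) holds if the support of $\kappa$ is small enough.

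For each $y$, the weight $\omega$ is $\cA$-measurable in $x$.
So in (ii) we may replace $g$ by $\EE(g \mid \cA)$ and, by approximation, assume that $g$ is a continuous function of a nil-map $\pi'$.
By Lemma~\ref{lem:equi}, the map $\tilde\pi = (\pi,\pi')$ is an equidistributed nil-map into some $\tilde X = \tilde G/\tilde\Gamma$.
As before, $(\tilde\pi(P_i))_i$ is equidistributed on an orbit $\tilde Y$ of a connected group $\tilde H \leq \tilde G^{k+1}$, and $\tilde Y$ contains the diagonal.
The natural projection $\pr$ maps $\tilde Y$ onto $Y$.
All these groups act with discrete stabilisers.
Comparing tangent spaces, we see that $\pr(\tilde H) = H$ and that $\tilde H$ contains the diagonal copy of $\tilde G$.

Each fibre of $\pr \colon \tilde Y \to Y$ is a compact homogeneous space of a closed subgroup of the nilpotent group $\tilde H$, so it carries a unique invariant probability measure.
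For a measure $\rho$ on $Y$, let $L\rho$ be the integral of these fibre measures against $\rho$.
The operator $L$ commutes with the action of $\tilde H$.
In particular, $L\mu_Y$ is the Haar measure $\mu_{\tilde Y}$, and so $L\nu = (\Omega \circ \pr)\mu_{\tilde Y}$.

Moreover, $L\mu_\Delta$ is invariant under the diagonal copy of $\tilde G$, so each of its $k+1$ marginals is the Haar measure of $\tilde X$.
The same holds for its translates under $\tilde H$, and hence for $L\nu$, which is an average of such translates.
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:szemeredi}]
For bounded $p$, the points with $y = \one$ suffice.
So if the theorem fails, there is an ultraproduct $K$ and an internal set $A \subseteq K$ of measure at least $\alpha$ with $\EE\prod_i\one_A(P_i) = 0$.
Let $c_0 = c(k,\alpha/4)$ be given by Proposition~\ref{prop:corners}.
Choose $0 < \eps \leq \alpha/2$ with $2(k+1)\eps < \alpha c_0/4$.

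Put $f = \EE(\one_A \mid \cD)$.
Approximate $f$ by a linear combination of basic functions, take the real part and truncate.
This gives a function
\[
 f'(z) = F\big(\pi(z),(\rho(z-\beta))_{\beta \in B}\big) \qquad\text{with}\qquad \|f - f'\|_1 \leq \eps,
\]
where $B \subseteq K$ is finite, $\pi \colon K \to X$ is an equidistributed nil-map, $\rho$ is a multiplicative nil-map, and $F$ is continuous with values in $[0,1]$.
For $\xi \in X$, define $F_\xi \colon (K^\times)^B \to [0,1]$ by $F_\xi((z_\beta)_\beta) = F(\xi,(\rho(z_\beta))_\beta)$.
Choose $\eta > 0$ such that $\|F_\xi - F_{\xi'}\|_\infty \leq \eps$ whenever $\xi$ and $\xi'$ are within distance $\eta$, and let $\omega$ be given by Lemma~\ref{lem:weight}.

The weight $\omega$ is $\cD$-measurable in $x$.
So Theorem~\ref{thm:structure} and Lemma~\ref{lem:weight}(ii) give
\begin{equation}\label{eq:final1}
 0 = \EE\,\omega\prod_i\one_A(P_i) = \EE\,\omega\prod_if(P_i) \geq \EE\,\omega\prod_if'(P_i) - (k+1)\eps.
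\end{equation}
By the Stone--Weierstrass theorem, Proposition~\ref{prop:counting} says that $(\pi(P_i),\rho(P_i-\beta))_{i,\beta}$ has the same distribution as $(\pi(P_i),\rho(v^{e_i}w_{s_{i,\beta}}))_{i,\beta}$, where $x,y,v,w$ are independent.
Together with Lemma~\ref{lem:weight}(i), this yields
\begin{equation}\label{eq:final2}
 \EE\,\omega\prod_if'(P_i) \geq \EE\,\omega\,\Lambda(\pi(P_0)) - (k+1)\eps,
 \qquad\text{where}\quad
 \Lambda(\xi) = \EE_{v,w}\prod_iF_\xi\big((v^{e_i}w_{s_{i,\beta}})_{\beta \in B}\big).
\end{equation}

Since $s_{i,\beta}(\one) = \beta$, each variable $w_s$ occurs in only one coordinate $\beta$, namely $\beta = s(\one)$.
For $z \in (K^\times)^B$, the substitution $w_s \mapsto w_sz_{s(\one)}$ therefore multiplies every argument of $F_\xi$ by $z$.
Averaging over $z$, we obtain
\[
 \Lambda(\xi) = \EE_{z,v,w}\prod_iF_\xi(z\cdot\psi_i(v,w)), \qquad \psi_i(v,w) = (v^{e_i}w_{s_{i,\beta}})_{\beta \in B}.
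\]
The maps $\psi_i$ are homomorphisms, so Proposition~\ref{prop:corners} gives $\Lambda(\xi) \geq c_0$ whenever $\EE F_\xi > \alpha/4$.

By $(\mathrm I_\infty)$, the average of $\EE F_\xi$ over $\xi \in X$ equals $\EE f' \geq \alpha/2$.
Hence $\EE F_\xi > \alpha/4$ on a set of Haar measure at least $\alpha/4$.
Lemma~\ref{lem:weight}(ii) now gives $\EE\,\omega\,\Lambda(\pi(P_0)) \geq \alpha c_0/4$.
With \eqref{eq:final1} and \eqref{eq:final2}, we obtain $0 \geq \alpha c_0/4 - 2(k+1)\eps$, contrary to the choice of $\eps$.
\end{proof}

\end{document}
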